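\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ri}{\mathrm{in}}
\newcommand{\ro}{\mathrm{out}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Im}{\mathop{\rm Im}}
\renewcommand{\Re}{\mathop{\rm Re}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Transverse Stability of Steplike KdV Waves]{Inverse Scattering on One-Dimensional Backgrounds and Transverse Stability of Steplike Korteweg--de Vries Waves}
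\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the KP-II equation on a cylinder by inverse scattering over an arbitrary smooth bounded one-dimensional background, for compactly supported transverse perturbations of any size. Each solution is a dressing of an exact KdV solution. For a class of backgrounds containing all Schwartz-type steplike finite-gap and steplike periodic potentials, the solution stays bounded and becomes one-dimensional, uniformly in space. A perturbation of size $\eps$ leaves it within $O(\eps)$ of that KdV solution for all time. In particular, dispersive shock waves are nonlinearly transversally stable in this sense.
\end{abstract}
\maketitle

\section{Introduction}

This paper develops direct and inverse scattering for the heat operator over a nondecaying one-dimensional background, and applies it to the transverse stability of Korteweg--de Vries (KdV) waves.

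Let $\T=\R/2\pi\mathbb{Z}$, and let $C_b^\infty$ be the space of smooth real functions which are bounded with all derivatives. A solution of the Kadomtsev--Petviashvili equation (KP-II) on $\R\times\T$ is a pair $u\in C^1(\R;C_b^\infty)$, $v\in C(\R;C_b^\infty)$ with
\begin{equation}\label{kp}
u_t-6uu_x+u_{xxx}+3v_y=0,\qquad v_x=u_y.
\end{equation}
For $v=0$ this is the KdV equation
\begin{equation}\label{kdv}
p_t-6pp_x+p_{xxx}=0.
\end{equation}
We take initial data
\begin{equation}\label{data}
u(x,y,0)=q(x)+w(x,y),\qquad q\in C_b^\infty(\R),\quad w\in C_c^\infty(\R\times\T),
\end{equation}
where $w$ is real and
\begin{equation}\label{mean}
\int_\T w\,dy=0,\qquad \int_\R w\,dx=0.
\end{equation}
The first condition only fixes the splitting in \eqref{data}. The second is the usual KP constraint. Our leading example is a \emph{steplike finite-gap} background, for which
\begin{equation}\label{step}
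\pa_x^k\big(q(x)-q_\pm(x)\big)=O(|x|^{-N}),\qquad x\to\pm\infty,\quad k,N\ge0,
\end{equation}
with two arbitrary finite-gap potentials $q_\pm$, constants included.

Scattering theory for such Schr\"odinger operators is due to Boutet de Monvel, Egorova, and Teschl \cite{BET}. It led to the solution of the KdV Cauchy problem \cite{EGT,ET}. For long-time asymptotics see \cite{EGKT,MLT}. Already for constant $q_-<q_+$ the solution is a dispersive shock wave, whose oscillatory zone grows without bound. The question behind \eqref{kp}, raised in \cite{KP} for solitons, is whether KdV waves survive perturbations depending on $y$.

For one line soliton nonlinear stability was proved by Mizumachi and Tzvetkov on the cylinder \cite{MT} and by Mizumachi on the plane \cite{Mi}. See also \cite{Po}, and \cite{Wu} for multi-line solitons. For cnoidal waves linear results are available \cite{KSF,HLP}, and for modulated waves there is a formal theory \cite{ABW}. We know of no nonlinear result for steplike waves. Inverse scattering for KP-II has been developed for decaying data \cite{ABF,Gr}, periodic data \cite{Kr}, perturbed solitons \cite{BPPP,Wu}, and small data periodic in $x$ and decaying in $y$ \cite{KPFS}. The last case leads, as ours does, to a Riemann--Hilbert problem with shift. The lack of a KP scattering theory for general nondecaying data is stressed in \cite{BDHO}.

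We attach to \eqref{data} a one-dimensional \emph{reduced potential} $p_0$ and show that $u$ is a dressing of the KdV solution $p$ starting at $p_0$ (Theorem~\ref{thmIST}). No smallness and no spectral assumption is needed. If $q$ is transparent at high energies, as is the case for \eqref{step}, then $u$ is bounded and
\[
\sup_{x,y}|u_y(x,y,t)|\to0,\qquad t\to\pm\infty .
\]
Every long-time profile of $u$ is a KdV solution isospectral to the corresponding profile of $p$. For a perturbation $\eps w$ we obtain
\[
\sup_x|p_0-q|=O(\eps^2),\qquad \sup_{x,y,t}|u-p|=O(\eps).
\]
This is our main result, Theorem~\ref{thmMain}. Its proof uses no long-time asymptotics for KdV. The reason is that the transverse scattering data live on the lines $\Im z=n/2$, $n\ne0$, where the Weyl functions of all bounded potentials obey the same estimates. Near the real axis we use only their Herglotz property. Eigenvalues, virtual levels, and the mutual location of the background spectra therefore require no case distinctions.

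Several ingredients come from earlier work. Zero counting reduces time-periodic parabolic equations on an interval to autonomous ones in \cite{CLM}. Our vanishing lemma follows the pattern of \cite{Zh}, and Herglotz positivity plays a related role in \cite{Ko}. We also use the dressing method \cite{ZS}, the scalar jump $1-|r|^2$ familiar from \cite{DZ}, and the trace formulas of \cite{GHSZ}.

Two matters are left open. We do not treat the plane, where the transverse data reach the real axis, and we do not relax the compact support of $w$.

Section~\ref{secW} collects facts on Weyl solutions, and Section~\ref{secD} solves the direct problem. Section~\ref{secV} contains the vanishing lemma. The reduced potential is constructed in Section~\ref{secR}, and the inverse problem is solved in Section~\ref{secI}. Section~\ref{secKP} contains the main theorems. The high-energy estimates are in two appendices.

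\section{The Weyl solutions of the background operator}\label{secW}

We write $z=\la+\I\eta$, $\ka=\sqrt{-z}$ with $\Re\ka\ge0$, and $\br{\ka}=(1+|\ka|^2)^{1/2}$. A function of $z$ is \emph{real} if $f(\bar z)=\ov{f(z)}$. Primes denote $x$-derivatives, and $W(f,g)=fg'-f'g$. An estimate $O(\ka^{-j})$ for a function of $x$ or $(x,y)$ is meant to hold for each derivative in these variables as well.

Let $H=-d^2/dx^2+q$ with $q\in C_b^\infty(\R)$. For $\eta\neq0$ let $\psi_\pm(z,x)$ be the Weyl solutions, square integrable near $\pm\infty$, with $\psi_\pm(z,0)=1$. Let $G(z,x,x')$ be the Green function and put
\[
m_\pm=\frac{\psi_\pm'}{\psi_\pm},\qquad g(z,x)=G(z,x,x)=\frac{\psi_+\psi_-}{W(\psi_+,\psi_-)}=\frac1{m_--m_+}.
\]
Then $\pm\Im m_\pm>0$ for $\eta>0$. These functions are continuous under locally uniform convergence of uniformly bounded potentials.

\begin{lemma}\label{lemW}
Fix $\delta>0$. The following estimates are uniform in $x$, in $|\eta|\ge\delta$, and in $q$ from bounded subsets of $C_b^\infty$.
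\begin{enumerate}[\rm(i)]
\item We have $|g|\ge c\br\ka^{-1}$, $g=(2\ka)^{-1}+O(\ka^{-3})$, and $m_\pm=\mp\ka+O(\ka^{-1})$. There are complete expansions in $\ka^{-1}$, whose coefficients are differential polynomials in $q$.
\item We have $|\Im m_\pm|\ge c\br\ka^{-1}$ and
\[
|\psi_\pm(z,x')/\psi_\pm(z,x)|\le C\br\ka\,\E^{-c|x-x'|/\br\ka},\qquad \pm(x'-x)\ge0.
\]
\item Fix $\la$ and $L$. Let $\Theta_\eta(x)\ge1$ be the Hilbert--Schmidt norm of the transfer matrix from $L$ to $x\ge L$. Then $|\psi_\pm(z,x)/\psi_\pm(z,L)|\,\Theta_\eta(x)^{\pm1}$ and its reciprocal are at most $C\br\ka^C$. Moreover, for all $0\le\eta<\eta'$ the quotient $\Theta_{\eta'}/\Theta_\eta$ is at least one and tends to infinity as $x\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The free Green function satisfies $\|G_0(z,x,\cdot)\|_2^2\le(2|\ka\eta|)^{-1}$. The resolvent identity gives $\|G(z,x,\cdot)\|_2^2+|g|\le C\br\ka^{-1}$. Since $(\pa_x+\pa_{x'})G=-Gq'G$, all derivatives of $g$ obey the same bound. For large $z$, iterate the identity
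\[
4(q-z)g^2=1+2gg''-(g')^2
\]
and use $m_\pm=(g'\mp1)/(2g)$. For bounded $z$ use $|\Im g|=|\eta|\,\|G(z,x,\cdot)\|_2^2\ge c$.

(ii). This follows from $\eta\int_x^\infty|\psi_+|^2=|\psi_+|^2\Im m_+$ and $|m_+|\le C\br\ka$, and likewise for $\psi_-$.

(iii). Expand the transfer matrix in the basis $\psi_\pm$. The two ratios have product $g(z,x)/g(z,L)$, so (i) and (ii) give the first claim. Each entry of the transfer matrix is entire of order $1/2$ in $z$ and has only real zeros. By the min-max principle, at least $(x-L)/\pi-1$ of them lie in $[-\|q\|_\infty,\|q\|_\infty+1]$. The Hadamard product gives the second claim.
\end{proof}

For almost every $\la$ define the modulus of the reflection coefficient by
\[
R_q(\la)=\left|\frac{m_+-\ov{m_-}}{m_+-m_-}\right|(\la+\I0)\in[0,1].
\]
It does not depend on $x$. We call two potentials \emph{isospectral} if they have the same spectrum and the same $R$. Finite-gap potentials are characterized by a finite band spectrum on which $R=0$ \cite{SY}. Hence anything isospectral to one of them lies on the same torus.

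\begin{remark}\label{remD}
Let $D(z,x)$ be a matrix which maps the Cauchy data of solutions for $q$ to those of solutions for $\tilde q$. Suppose it is real and holomorphic in a strip around $\R$, bounded in $x$ for each $z$, and has positive determinant on $\R$. Then $q$ and $\tilde q$ are isospectral. Indeed, $\det D$ is independent of $x$. So $D$ preserves exponential dichotomy, which characterizes the resolvent set, and it maps Weyl solutions to Weyl solutions. Finally, $R$ is invariant under real M\"obius maps.
\end{remark}

By \cite[Theorem~1.1]{Wa}, for each $p_0\in C_b^\infty(\R)$ equation \eqref{kdv} has a unique solution $p\in C^\infty(\R;C_b^\infty)$ with $p(\cdot,0)=p_0$. The equations
\begin{equation}\label{lax}
-\psi''+p\psi=z\psi,\qquad \psi_t=(4z+2p)\psi'-p'\psi
\end{equation}
are compatible. The propagator of the second one is a matrix as in Remark~\ref{remD}. Thus the flow is isospectral and takes Weyl solutions to Weyl solutions.

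Let $\chi$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. We call $q\in C_b^\infty$ \emph{transparent at high energies}, and write $q\in\cT$, if
\[
\int_1^\infty\la^N\big(R_{\chi q}(\la)+R_{(1-\chi)q}(\la)\big)d\la<\infty\quad\text{for all }N.
\]
The next lemma is proved in Appendix~\ref{appB}.

\begin{lemma}\label{lemT}
The class $\cT$ contains every $q$ satisfying \eqref{step}, where each of $q_\pm\in C_b^\infty$ is periodic or has $R_{q_\pm}=0$ above some energy. If $p_0\in\cT$, then $p(\cdot,t)$ is bounded in $C_b^\infty$ uniformly for $t\in\R$.
\end{lemma}

\section{The direct scattering problem}\label{secD}

Let $w$ be supported in $|x|<L$. We study the heat equation
\begin{equation}\label{heat}
\Psi_y=\Psi''-(q+w)\Psi,\qquad \Psi=\E^{-zy}\Phi(x,y),
\end{equation}
with $\Phi$ smooth and $2\pi$-periodic in $y$. The Fourier coefficients of $\Phi$ satisfy
\[
(H-\zeta_l)\Phi_l=-(w\Phi)_l,\qquad \zeta_l=z-\I l.
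\]
On each of the half-planes $\pm x\ge L$, the real solution $F=\Re\Psi$ is therefore a sum of terms
\[
F_\nu=\Re\big(c_\nu\,\psi_{\sign\nu}(\la+\I|\nu|,x)\,\E^{-(\la+\I|\nu|)y}\big),\quad\nu\ne0,\qquad F_0=\E^{-\la y}\varphi(x).
\]
Here $\nu\in\pm\eta+\mathbb{Z}$, and $\varphi$ is a real solution of $H\varphi=\la\varphi$. We call $\nu$ the \emph{index} of the term.

\begin{lemma}\label{lemS}
Let $F\not\equiv0$. Suppose its indices are bounded below on the right and bounded above on the left. Then the least index $\nu_+$ on the right and the greatest index $\nu_-$ on the left satisfy $\nu_+\le\nu_-$. If they are equal, $F$ and $F'$ have no common zero.
\end{lemma}

\begin{proof}
By unique continuation \cite{Mz}, $F$ does not vanish on a half-plane, so $\nu_\pm$ are finite. The Cauchy data of $F_\nu$ at $x=L$ decay rapidly in $\nu$. By Lemma~\ref{lemW}, as $x\to+\infty$ the vector $\E^{\la y}(F_\nu,F_\nu')$ has size $\Theta_{|\nu|}^{-\sign\nu}$, uniformly in $y$. For $\nu=0$ its size lies between multiples of $\Theta_0^{-1}$ and $\Theta_0$. Hence $F_{\nu_+}$ dominates the sum of all other terms. Likewise $F_{\nu_-}$ dominates as $x\to-\infty$.

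Fix $x_\pm$ with $\pm x_\pm$ large. On the lines $x=x_\pm$ we can write $(F,F')=\varrho(\sin\vartheta,\cos\vartheta)$ with $\varrho>0$ and $\vartheta=-\nu_\pm y+O(1)$. Let $Z(y)$ count the zeros of $F(\cdot,y)$ in $[x_-,x_+]$. By the Sturm--Angenent theorem \cite{An}, the number of zeros in an interval at whose ends $F\ne0$ is finite and nonincreasing in $y$, and it drops whenever a multiple zero occurs. The zeros passing through $x_\pm$ are simple and are counted by $\vartheta$. Thus
\[
0\le Z(y)\le(\nu_--\nu_+)y/\pi+C-Z^*(y),
\]
where $Z^*(y)$ is the number of times in $(0,y)$ with a multiple zero. This proves $\nu_+\le\nu_-$.

Suppose there is a multiple zero, which we may take between $x_\pm$. Enclose it in a small rectangle with no zeros on the lateral sides and only simple zeros on the other two. The drop in their number persists under small $C^1$ changes of $F$. Since $\E^{\la y}F$ is quasi-periodic in $y$, the drop recurs infinitely often. Then $Z^*\to\infty$, so $\nu_+<\nu_-$.
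\end{proof}

\begin{corollary}\label{corS}
Let $\eta>0$. Suppose $\Phi\not\equiv0$ has only indices $\ge\eta$ on the right and $\le\eta$ on the left. At each end write its part of index $\eta$ as $\alpha\psi_++\beta\,\E^{2\I\eta y}\ov{\psi_+}$. If $\beta=0$ at one end, then $\Im(\ov\Phi\Phi')>0$ everywhere, and $|\alpha|>|\beta|$ at both ends.
\end{corollary}

\begin{proof}
Apply the lemma to $\Re(c\Psi)$, $c\neq0$. At the end where $\beta=0$ we have $\alpha\ne0$, since otherwise all these functions would vanish. So each of them has $\nu_+=\nu_-=\eta$ and no multiple zero. Hence $\Im(\ov\Phi\Phi')$ never vanishes, and $|\alpha|\ne|\beta|$ at both ends. Near either end its sign is that of $|\alpha|^2-|\beta|^2$.
\end{proof}

Put $S_0=\{|\eta|\le\frac12\}$, and for $n\ge1$ put $S_n=\{\frac n2\le\eta\le\frac{n+1}2\}$ and $\Gamma_n=\{\eta=\frac n2\}$. For $z\in S_n$ define $\mathcal G_\pm$ on each Fourier mode. For $0\le l\le n$ it is the Volterra inverse of $H-\zeta_l$ which vanishes for $\pm x\ge L$. For all other $l$ it is the resolvent $(H-\zeta_l)^{-1}$. The Jost solutions are defined for $\eta>0$ by
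\begin{equation}\label{jost}
\Phi_\pm+\mathcal G_\pm(w\Phi_\pm)=\psi_\pm,\qquad N_\pm=\Phi_\pm/\psi_\pm .
\end{equation}
On a horizontal line, ``in'' denotes the boundary value from the side facing the real axis and ``out'' the other one.

For $|\eta|<\frac12$ let $E(z)$ be the space of solutions $\Phi$ with $\Phi_l\in L^2(\R)$ for all $l\ne0$. A \emph{frame} is a map $e_x:\Phi\mapsto(\varphi(x),\varphi'(x))^T$ of one of two kinds. In a point frame $\varphi=\Phi(\cdot,0)$. In a mean frame $\varphi=\Phi_0$ and $|x|\ge L$.

\begin{lemma}\label{lemD}
Equations \eqref{jost} are uniquely solvable, and the following properties hold.
\begin{enumerate}[\bf I.]
\item $\Phi_\pm$ is holomorphic on each $S_n\cap\{\eta>0\}$, and $\pm\Im(\ov{\Phi_\pm}\Phi_\pm')>0$. There are continuous functions $r_\pm(z)$ with
\begin{equation}\label{jump}
\Phi_\pm^\ri=\Phi_\pm^\ro+r_\pm\E^{\I ny}\,\ov{\Phi_\pm^\ro},\qquad |r_\pm|<1,\qquad z\in\Gamma_n .
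\end{equation}
\item Every frame is an isomorphism $E(z)\to\mathbb{C}^2$. Transition matrices between frames are real and holomorphic, with positive determinant on $\R$. For $|\eta|\le\frac38$ they are $O(\E^{C|\ka|})$. So are the values of $\Phi$ and its derivatives at any fixed point, expressed in any frame.
\item Let $s_0=\frac12\int_{-\infty}^xw\,dx'$ and $\eta\ge\frac18$. For every $N$:
\begin{enumerate}[\bf(a)]
\item $N_\pm=1\mp s_0/\ka+O(\ka^{-2})$, locally uniformly in $x$.
\item $|r_\pm(z)|\le C_N\br\la^{-1}(n+\max(\la,0))^{-N}$ on $\Gamma_n$.
\item The $y$-mean of $N_\pm$ equals $1$ for $\pm x\ge L$. For $\mp x\ge L$ it equals $A_\pm(z)+O(\ka^{-N}\br x^{-N})$, where $A_\pm=1+O(\ka^{-2})$.
\item For $\eps w$ in place of $w$, $0\le\eps\le1$, the bound in {\bf(b)} gains a factor $\eps$, and the $y$-mean of $N_\pm$ is $1+O(\eps^2\ka^{-2})$ uniformly in $x$.
\end{enumerate}
\end{enumerate}
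\end{lemma}

\begin{proof}
By reflection it suffices to treat the sign $+$. The operator $\mathcal G_+w$ is compact (Appendix~\ref{appA}). A solution of the homogeneous equation has indices $\le|\eta|$ on the left. On the right its indices exceed $|\eta|$, unless $|\eta|=\frac{n+1}2$. So it vanishes by Lemma~\ref{lemS}, also for real $z$. In the remaining case we may take $\eta>0$. Then $\beta=0$ on the left and $\alpha=0$ on the right, and Corollary~\ref{corS} shows that it vanishes. Thus $1+\mathcal G_+w$ has a holomorphic inverse on all of $S_n$.

{\bf I}. Positivity is Corollary~\ref{corS}. On $\Gamma_n$, the part of $\Phi_+^\ri$ of index $n/2$ on the right is $\psi_++r_+\E^{\I ny}\ov{\psi_+}$. This defines $r_+$. On the left $\beta=0$, hence $|r_+|<1$. The difference of the two sides of \eqref{jump} has indices $>n/2$ on the right and $\le n/2$ on the left, so it is zero.

{\bf II}. The map $\varphi\mapsto(1+\mathcal G_+w)^{-1}\varphi$ takes the solutions of $H\varphi=z\varphi$ onto $E(z)$, and $\Phi_0=\varphi$ for $x\ge L$. This settles the mean frames. Point frames are injective for nonreal $z$ by the opposite signs in {\bf I}. For real $z$ they are injective by Lemma~\ref{lemS}, since $\nu_+\ge0\ge\nu_-$.

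The remaining claims are proved in Appendix~\ref{appA}.
\end{proof}

\section{Cauchy integrals and a vanishing lemma}\label{secV}

Fix a background and a point $x$. We describe a real row function $\mu=(a,b)$ by
\begin{equation}\label{comp}
\mu_\pm=a+b\,m_\pm,\qquad a=g(m_-\mu_+-m_+\mu_-),\qquad b=g(\mu_--\mu_+).
\end{equation}
Let $\Lambda$ be one of the contours $\Sigma=\{|\eta|=\frac14\}$ and $\Gamma=\bigcup_{n\ge1}\{|\eta|=\frac n2\}$, oriented with the inner side on the left. Let $\Lambda_n$ be its upper lines. Let $X$ be the real Hilbert space of pairs $h=(h_+,h_-)$ of complex functions with
\[
\|h\|^2=\sum_nn^4\int_{\Lambda_n}|h|^2\br\la^{-1/2}d\la<\infty.
\]
Convert $h$ to a row $(h_a,h_b)$ by \eqref{comp}, extend it by conjugation to the lower lines, and set
\[
\cC h(z)=\frac1{2\pi\I}\int_\Lambda\frac{(h_a,h_b)(\zeta)}{\zeta-z}\,d\zeta .
\]
This row is real, and $(\cC h)_\pm^\ri-(\cC h)_\pm^\ro=h_\pm$. We use three facts.

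(C1) The weights $\br\la^{\pm1/2}$ are Muckenhoupt weights. Hence on each line $\eta\ge\frac18$ the norm of $(\cC h)_\pm$ in $L^2(\br\la^{-1/2}d\la)$ is at most $C\br\eta^{1/2}\|h\|$.

(C2) Multiply by a bounded function which vanishes at infinity and decays rapidly in $n$. Then the operators $h\mapsto(\cC h)^\ri_\pm$ and $h\mapsto-(\cC h)^\ro_\pm$ may be replaced, up to compact errors, by the Hardy projections on each line conjugated with $\br\la^{1/4}$. These are orthogonal projections in $X$. Indeed, the error kernels are smooth and $O(|\zeta|^{-1})$ for $z$ in a compact set. By Lemma~\ref{lemW}, the operators are norm continuous under locally uniform convergence of backgrounds bounded in $C_b^\infty$.

(C3) Call $h$ \emph{fast} if $\sum_nn^8\int_{\Lambda_n}|h|^2\br\la^{1/2}d\la<\infty$. Then
\begin{equation}\label{defs}
s=\frac1{2\pi\I}\int_\Lambda h_b\,d\zeta\in\R
\end{equation}
converges. If $\cC h=(a,b)$, then $zb+s$ is the Cauchy integral of $\zeta h_b$. So on horizontal lines $a\in L^2(\br\la^{1/2}d\la)$ and $zb+s\in L^2(\br\la^{-1/2}d\la)$. At distance $\ge\frac18$ from $\Lambda$, the Cauchy--Schwarz inequality gives $a=O(|z|^{-1/4})$ and $b=O(|z|^{-3/4})$.

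\begin{lemma}\label{lemV}
Let $M_\pm$ be holomorphic in $0<\eta<\frac12$, with $\pm\Im M_\pm>0$ and $M_\pm=\mp\ka+O(1)$ on $\eta=\frac38$. Assume that neither extends to a real meromorphic function in $|\eta|<\frac12$. Let $a,b,Y$ be real and holomorphic in $|\eta|<\frac12$, and $O(\E^{C|z|})$ for $|\eta|\le\frac38$. Let $Y\ge0$ on $\R$ and $Y\not\equiv0$. Suppose that
\[
Q=Y\,\frac{(a+bM_+)(a+bM_-)}{M_--M_+}
\]
extends holomorphically to $\eta>0$, is polynomially bounded for $\eta\ge\frac38$, and is integrable on $\eta=\frac38$. Then $a=b=0$.
\end{lemma}

\begin{proof}
Write $Q=Y\,(a,b)\mathbf M(a,b)^T$ with a symmetric matrix $\mathbf M$. For constant real $(a,b)$ this quadratic form has nonnegative imaginary part. By the Schwarz--Pick lemma, $\eta\mathbf M(\la+\I\eta)$ is polynomially bounded for $0<\eta\le\frac38$. By Fatou's theorem it tends to zero for almost every $\la$ as $\eta\downarrow0$.

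Let $\phi$ be bounded and holomorphic on $|\eta|\le\frac38$ and nonnegative on $\R$. The integral of $Q\phi\,\E^{-\tau z^2}$, $\tau>0$, over a line of height $\eta\in(0,\frac38]$ is independent of $\eta$. Replace all factors other than $\mathbf M$ by their values at $\la$. The resulting integral has nonnegative imaginary part, and the error tends to zero with $\eta$ by dominated convergence. Letting $\tau\downarrow0$ we get
\[
I(\phi):=\Im\int_{\eta=3/8}Q\phi\,dz\ge0 .
\]
Now $Q$ belongs to the Hardy space $H^1$ of $\eta>\frac38$, so $I(1)=0$. Applying the inequality to $\phi$ and to $C-\phi$ gives $I(\phi)=0$. For $\phi=(z-\zeta)^{-1}(z-\bar\zeta)^{-1}$ with $\Im\zeta>\frac38$ this says $\Im Q(\zeta)=0$. Hence $Q\equiv0$, and one of $a+bM_\pm$ vanishes identically. The assumption on $M_\pm$ forces $b=0$, and then $a=0$.
\end{proof}

The functions $M_\pm=m_\pm$ are admissible, since a half-line operator with bounded potential has nonempty essential spectrum.

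\begin{corollary}\label{corV}
Let $\Lambda=\Gamma$, and let $\gamma_\pm$ be measurable with $|\gamma_\pm|\le|r_\pm|$. If $\mu=\cC h$, $h\in X$, satisfies $\mu_\pm^\ri=(1+\gamma_\pm)\mu_\pm^\ro$, then $h=0$.
\end{corollary}

\begin{proof}
We have $\sup|r_\pm|<1$. For each $n$, a Neumann series in $L^2(\Gamma_n)$ gives a function $Y_{n,\pm}$ with $Y_{n,\pm}^\ro=(1+\gamma_\pm)Y_{n,\pm}^\ri$. Here $Y_{n,\pm}-1$ is the Cauchy integral over $\Gamma_n$ of a density with norm at most $C\|r_\pm\|_{L^2(\Gamma_n)}$. These norms are summable, so
\[
Y_\pm(z)=\prod_nY_{n,\pm}(z)\,\ov{Y_{n,\pm}(\bar z)}
\]
converges. It is nonnegative on $\R$ and tends to $1$ along $\R$. The product $\mu_\pm Y_\pm$ has equal $L^1_{\rm loc}$ boundary values on each line, so it is holomorphic for $\eta>0$. Its $L^1$ norms on unit squares in $\eta\ge\frac18$ grow polynomially, which gives a polynomial bound for $\eta\ge\frac38$. By (C1), Lemma~\ref{lemV} applies to $Q=Y_+Y_-\,g\,\mu_+\mu_-$.
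\end{proof}

\section{The reduced potential}\label{secR}

We now identify $E(z)$ with the solution space of a Schr\"odinger equation.

A \emph{section} is a real holomorphic family of linear functionals $\ell(z)$ on $E(z)$, $|\eta|<\frac12$, with two properties. In any frame it is $O(\E^{C|z|})$ for $|\eta|\le\frac38$, and the functions $f_\pm=\ell\Phi_\pm$ extend holomorphically to $\eta>0$. A section is \emph{null at $x$} if $f_\pm/\psi_\pm(\cdot,x)$ are polynomially bounded for $\eta\ge\frac38$ and lie in $L^2(\br\la^{-1/2}d\la)$ on $\eta=\frac38$. It is \emph{normalized at $x$} if the same holds for $f_\pm/\psi_\pm(\cdot,x)-1$.

\begin{theorem}[the reduced potential]\label{thmR}
For each $x$ there is exactly one section $\ell_x$ normalized at $x$. The functions $f_\pm(z,x)=\ell_x\Phi_\pm$ are Weyl solutions for a potential $p_0\in C_b^\infty(\R)$, and
\begin{equation}\label{fas}
f_\pm/\psi_\pm=1+O(|z|^{-1/4}),\qquad\eta\ge\tfrac38 .
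\end{equation}
The pair $(\ell_x,\ell_x')$ is an isomorphism $E(z)\to\mathbb{C}^2$. For a perturbation $\eps w$ with small $\eps$ we have $\|p_0-q\|_{C^k}\le C_k\eps^2$.
\end{theorem}

\begin{proof}
\emph{Step 1: null sections vanish.} Work in the point frame at $0$ and put
\[
M_\pm=\Phi_\pm'/\Phi_\pm,\qquad \Delta=W(\Phi_+,\Phi_-)/W(\psi_+,\psi_-).
\]
By {\bf II}, $M_\pm$ is a real holomorphic M\"obius image of $m_\pm(z,\pm L)$. Together with {\bf I} and {\bf III}, this gives the hypotheses on $M_\pm$ in Lemma~\ref{lemV}. The function $\Delta$ has no zeros and is $1+O(\ka^{-2})$. Its winding number along $\eta=\frac14$ is zero, by the homotopy $\eps w$, $0\le\eps\le1$. Exponentiating the Cauchy integral of $\log\Delta$ over $\Sigma$, we find a real $Y$ with $Y^\ri=\Delta Y^\ro$. It is positive on $\R$, the functions $Y^{\pm1}$ are bounded, and $Y^\ro\to1$ at infinity. The jump relation continues $Y^\ri$ to $|\eta|<\frac12$. For a null section Lemma~\ref{lemV} applies to
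\[
Q=Y^\ri\frac{f_+f_-}{W(\Phi_+,\Phi_-)}=Y^\ro g(z,x)\frac{f_+f_-}{\psi_+(z,x)\psi_-(z,x)} .
\]
In particular, normalized sections are unique.

\emph{Step 2: existence.} Use the point frame for $|x|\le L+1$ and the mean frame for $|x|\ge L$. Accordingly let $\tilde N_\pm$ and $\tilde s_0$ be the values at $y=0$, or the means, of $N_\pm$ and $s_0$. On $\Lambda=\Sigma$ we seek $\mu=(a,b)=(1,0)+\cC h$ with
\begin{equation}\label{rh0}
\mu_\pm^\ro=\tilde N_\pm\mu_\pm^\ri+\tilde N_\pm'\,g\,(\mu_-^\ri-\mu_+^\ri).
\end{equation}
This says that for $\ell_x=\mu^\ri e_x$ the function $\ell_x\Phi_\pm$ continues across $\Sigma$ as $\psi_\pm\mu_\pm^\ro$. Since $\Phi_\pm$ span $E(z)$, the functional extends to $|\eta|<\frac12$. It is then a normalized section.

Write \eqref{rh0} as $\mu^\ro=J\mu^\ri$ in the components $\mu_\pm$. By {\bf III},
\[
J=I+\ka^{-1}\diag(-\tilde s_0,\tilde s_0)+O(\ka^{-2})
\]
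uniformly in $x$. Further, $\det J$ is the function $\Delta$ of the chosen frame, so it has no zeros and winding number zero. The equation for $h$ is
\begin{equation}\label{sie0}
h-(I-J)(\cC h)^\ri=(I-J)(1,1)^T .
\end{equation}
By (C2), its operator is a compact perturbation of $1-P+JP$, where $P$ is a Hardy projection. The latter is Fredholm, with index given up to sign by the winding number of $\det J$ \cite{CG}. A homogeneous solution gives a null section. Hence \eqref{sie0} is uniquely solvable.

\emph{Step 3: uniformity in $x$.} Let $x_j\to+\infty$. Along a subsequence $q(x_j+\cdot)$ converges locally uniformly, and $J\to\diag(1,A_-)$ by {\bf III (c)}. The operators in \eqref{sie0} converge in norm. The limit has index zero. It is injective by Step 1, applied with the limiting Weyl functions as $M_\pm$ and with $\Delta=A_-$. The same argument works at $-\infty$. So the inverses are uniformly bounded, and $h$ is bounded in $X$ with all its $x$-derivatives.

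\emph{Step 4: the Schr\"odinger equation.} By \eqref{sie0}, $h$ is the sum of a fast density and the density of the row $(0,\tilde s_0z/(z^2+1))$. The Cauchy integral of this row vanishes for $|\eta|>\frac14$. So (C3) applies to $\mu^\ro-(1,0)$ and its $x$-derivatives, with a function $s\in C_b^\infty$. Put $p_0=q+2s'$. For $\eta>\frac14$ we have $f_\pm=a\psi_\pm+b\psi_\pm'$, and therefore $f_\pm''+(z-p_0)f_\pm=\tilde a\psi_\pm+\tilde b\psi_\pm'$ with
\[
\tilde a=a''+2qb'+q'b-2(zb+s)'-2s'(a-1),\qquad\tilde b=2a'+b''-2s'b .
\]
By (C3) the section $\ell_x''+(z-p_0)\ell_x$ is null, hence zero. We also get \eqref{fas}. Since $a,b$ are bounded in $x$, the function $f_\pm$ is square integrable near $\pm\infty$ for $\eta>\frac14$. By analyticity it is a multiple of the Weyl solution for all $\eta>0$.

\emph{Step 5: the determinant.} In the point frame at $0$,
\[
Y^\ri\det(\ell_x,\ell_x')=Y^\ro\,W(f_+,f_-)/W(\psi_+,\psi_-).
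\]
The two sides define an entire function which tends to $1$ for $|\eta|\ge\frac38$. By the Phragm\'en--Lindel\"of principle in the strip it is identically $1$. Thus
\begin{equation}\label{det}
\det(\ell_x,\ell_x')=1/Y^\ri,
\end{equation}
and $f_\pm$ are nontrivial solutions.

Finally, for small $\eps$ we may use the means in \eqref{rh0} for all $x$. Then $J=I+O(\eps^2\ka^{-2})$ by {\bf III (d)}. The Neumann series gives the normalized section, with $s=O(\eps^2)$ in every $C^k$.
\end{proof}

The proof of the next lemma is given in Appendix~\ref{appB}.

\begin{lemma}\label{lemC}
If $q\in\cT$, then $p_0\in\cT$, and for perturbations $\eps w$ the bounds on $p$ in Lemma~\ref{lemT} are uniform in small $\eps$. If $q$ is steplike finite-gap, so is $p_0$, with backgrounds isospectral to $q_\pm$.
\end{lemma}

\section{The inverse scattering problem}\label{secI}

Let $p$ be the KdV solution with initial value $p_0$, and evolve $f_\pm$ by \eqref{lax}. From now on $m_\pm$, $g$, and $\cC$ refer to $p(\cdot,t)$, and $\Lambda=\Gamma$. We seek $\mu=(a,b)=(1,0)+\cC h$ with
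\begin{equation}\label{rh}
\mu_\pm^\ri=\mu_\pm^\ro+r_\pm\E^{\I\theta_\pm}\ov{\mu_\pm^\ro},\qquad
\E^{\I\theta_\pm}=\E^{\I ny}\,\frac{\ov{f_\pm(z,x,t)}}{f_\pm(z,x,t)},\qquad z\in\Gamma_n .
\end{equation}
Note that $\theta_\pm$ is real, whatever the behavior of $p$. Equivalently,
\begin{equation}\label{sie}
(1-T)h=r\E^{\I\theta},\qquad (Th)_\pm=r_\pm\E^{\I\theta_\pm}\ov{(\cC h)_\pm^\ro}.
\end{equation}
By (C2), $T$ is a compact perturbation of an operator of norm at most $\sup|r_\pm|<1$. A homogeneous solution satisfies the hypothesis of Corollary~\ref{corV}, with $\gamma_\pm=r_\pm\E^{\I\theta_\pm}\ov{\mu_\pm^\ro}/\mu_\pm^\ro$ where $\mu_\pm^\ro\neq0$ and $\gamma_\pm=0$ elsewhere. Hence $1-T$ is invertible at every point $(x,y,t)$.

To obtain uniform bounds we need the limits of \eqref{rh}. Let $I\ni0$ be a closed time interval on which $p$ is bounded in $C_b^\infty$.

\begin{lemma}\label{lemL}
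Let $t_j\in I$ and $|x_j|+|t_j|\to\infty$. Along a subsequence, $p(x_j+\cdot,t_j)$ converges locally uniformly, and there are functions $d_\pm$ on $\Gamma$, piecewise equal to $1$ or $1-|r_\pm|^2$, with the following property. Let $c\in\{0,1\}$, let $y_j\in\T$, and suppose that at the points $(x_j,y_j,t_j)$
\[
h_j\rightharpoonup h,\qquad(1-T_j)h_j-c\,r\E^{\I\theta_j}\to0\quad\text{in }X .
\]
Then $\mu=(c,0)+\cC h$, formed with the limiting background, satisfies
\begin{equation}\label{rhl}
\mu_\pm^\ri=d_\pm\mu_\pm^\ro .
\end{equation}
A fixed shift of $(x_j,t_j)$ does not change $d_\pm$.
\end{lemma}

\begin{proof}
Put $\tau_j=|x_j|+|t_j|$ and assume $(x_j,t_j)/\tau_j\to(\alpha,\beta)$. The derivatives of $\log f_\pm$ in $x$ and $t$ are $m_\pm$ and $(4z+2p)m_\pm-p'$. By Lemma~\ref{lemW}, a subsequence of $\tau_j^{-1}\log f_\pm(z,x_j,t_j)$ converges in $\eta>\frac18$ to a holomorphic function
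\[
\Omega_\pm=\pm4\beta\ka^3\mp\alpha\ka+O(|\beta\ka|+1).
\]
This limit is insensitive to fixed shifts. Since $|\alpha|+|\beta|=1$, the function $\Im\Omega_\pm$ is unbounded on each $\Gamma_n$ as $\la\to+\infty$. Drop the sign $\pm$. We have shown that $\theta_j/\tau_j$ converges holomorphically near $\Gamma_n$ to a function $\vartheta$ whose critical points on $\Gamma_n$ are isolated.

Consider an interval on which $d\vartheta/d\la<0$. The functions $\ov{\mu_j^\ro}$ continue holomorphically below it, with uniform $L^2$ bounds on horizontal segments. There $\E^{\I\theta_j}$ is bounded and tends to zero. So $\E^{\I\theta_j}\ov{\mu_j^\ro}\rightharpoonup0$ on the interval, and \eqref{rhl} holds with $d=1$.

Where $d\vartheta/d\la>0$, rewrite the jump as
\[
\mu_j^\ri-r\E^{\I\theta_j}\ov{\mu_j^\ri}=(1-|r|^2)\mu_j^\ro+o(1).
\]
Continuing upwards gives $\E^{\I\theta_j}\ov{\mu_j^\ri}\rightharpoonup0$, so $d=1-|r|^2$.
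\end{proof}

\begin{lemma}\label{lemB}
The inverse of $1-T$ is uniformly bounded on $\R\times\T\times I$. The solution $h$ of \eqref{sie} and its derivatives in $x,y$ are uniformly fast. Hence the function $s(x,y,t)$ of \eqref{defs} is bounded in $C_b^\infty(\R\times\T)$ for $t\in I$.
\end{lemma}

\begin{proof}
Otherwise there are points $(x_j,y_j,t_j)$ and unit vectors $h_j$ with $(1-T_j)h_j\to0$. By continuity the points tend to infinity. Lemma~\ref{lemL} and Corollary~\ref{corV} give $h_j\rightharpoonup0$ along a subsequence. By (C2), $\limsup\|T_jh_j\|\le\sup|r_\pm|<1$, a contradiction.

Since $\theta_\pm'=-2\Im m_\pm$, all derivatives of $r\E^{\I\theta}$ in $x,y$ satisfy {\bf III (b)}. Differentiating \eqref{sie} bounds the derivatives of $h$ in $X$. Using the equation once more, the factor $\br\la^{-1}$ in {\bf III (b)} shows that they are fast.
\end{proof}

\begin{lemma}\label{lemK}
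The functions
\begin{equation}\label{sol}
u=p+2s_x,\qquad v=2s_y
\end{equation}
solve \eqref{kp} with initial value \eqref{data}.
\end{lemma}

\begin{proof}
First cut $r_\pm$ off to compact support. Then $a=1+a_1/z+\cdots$ and $b=-s/z+\cdots$ near infinity. For $\Psi_\pm=\E^{-zy}(af_\pm+bf_\pm')$ the jump reads $\Psi_\pm^\ri=\Psi_\pm^\ro+r_\pm\ov{\Psi_\pm^\ro}$. This relation is preserved by the real operators
\[
\mathcal L=\pa_y-\pa_x^2+u,\qquad\mathcal B=\pa_t+4\pa_x^3-6u\pa_x-3u_x-3v .
\]
By \eqref{lax}, $\mathcal L\Psi_\pm$ and $\mathcal B\Psi_\pm$ have the same form as $\Psi_\pm$. The row belonging to $\mathcal L\Psi_\pm$ is
\begin{equation}\label{row}
\big(a_y-a''+2s'a-2(p-z)b'-p'b,\ \ b_y-b''-2a'+2s'b\big).
\end{equation}
It is $O(1/z)$, so it solves the homogeneous problem and vanishes. The $1/z$ term of its second entry gives $2a_1'=s''-s_y-2ss'$. The row belonging to $\mathcal B\Psi_\pm$ is
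\[
(6s''-12a_1'-12ss'-3v,\ 0)+O(1/z)=O(1/z),
\]
so it vanishes too. Now $[\mathcal B,\mathcal L]$ is multiplication by $u_t-6uu_x+u_{xxx}+3v_y$, and \eqref{kp} follows.

As the cutoff is removed, $T$ and its derivatives in $x,y$ converge in norm, uniformly on compact time intervals. By Lemma~\ref{lemB}, $s$ converges in $C_b^\infty$. So \eqref{kp} and the vanishing of \eqref{row} hold for the full data.

For $t=0$ define a row $\tilde\mu=(\tilde a,\tilde b)$ by $\Phi_\pm=\tilde af_\pm+\tilde bf_\pm'$. For $|\eta|<\frac12$ it is evaluation at $(x,y)$ composed with $(\ell_x,\ell_x')^{-1}$. So it is real and holomorphic there, and $O(\E^{C|z|})$ for $|\eta|\le\frac38$ by \eqref{det}. By {\bf III (a)} and \eqref{fas} it tends to $(1,0)$ for $|\eta|\ge\frac38$, hence also in the strip by Phragm\'en--Lindel\"of. By \eqref{jump} it satisfies \eqref{rh}, and its jump $\tilde h$ is fast. The function $\tilde\mu-(1,0)-\cC\tilde h$ is entire, polynomially bounded, and tends to zero along $\R$. Thus it vanishes, and $\tilde\mu=\mu$. The nowhere vanishing function $\E^{-zy}\Phi_+$ now solves the heat equation with both $q+w$ and $u(\cdot,\cdot,0)$. So these potentials agree.
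\end{proof}

\section{The KP-II equation with steplike initial data}\label{secKP}

\begin{theorem}[solution of the Cauchy problem]\label{thmIST}
For all data \eqref{data}, \eqref{mean}, equation \eqref{kp} has a global solution, and $u$ is unique. It is given by \eqref{sol}, where $p$ is the KdV evolution of the reduced potential. It is bounded in $C_b^\infty$ on every time interval containing $0$ on which $p$ is.
\end{theorem}

\begin{proof}
Only uniqueness remains. For two solutions put $U=u_1-u_2$, $V=v_1-v_2$, and $\alpha=3(u_1+u_2)$. Then $U_t+U_{xxx}-(\alpha U)_x+3V_y=0$ and $V_x=U_y$. For a smooth cutoff $\phi(x)\ge0$,
\[
\frac d{dt}\iint\phi U^2=\iint\phi\,\alpha_xU^2+\iint\big(\phi'''U^2-\phi'(3U_x^2+\alpha U^2+3V^2)\big).
\]
The last integral stays bounded when $\phi$ is dilated. By Gronwall's inequality $U$ is bounded in $L^2$ on compact time intervals. The differentiated equation gives the same for $U_x$.

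Let $\Pi$ be the Fourier projection onto $\delta<|\xi|<\delta^{-1}$, $|l|<\delta^{-1}$. On its range $\pa_x^3+3\pa_x^{-1}\pa_y^2$ is bounded and skew-adjoint, so $\frac d{dt}\|\Pi U\|^2=2\br{\Pi U,(\alpha U)_x}$. Letting $\delta\downarrow0$ gives $\|U(t)\|^2=\int_0^t\iint\alpha_xU^2$. Hence $U=0$.
\end{proof}

\begin{theorem}[transverse stability]\label{thmMain}
Let $q\in\cT$, and let $w$ satisfy \eqref{data}, \eqref{mean}, with no restriction on its size. Let $u$ be the KP-II solution and $p$ the KdV evolution of the reduced potential $p_0$.
\begin{enumerate}[\rm(i)]
\item Both $u$ and $p$ are bounded in $C_b^\infty$, uniformly for $t\in\R$.
\item We have $\sup_{x,y}|u_y(x,y,t)|\to0$ as $t\to\pm\infty$. If $|x_j|+|t_j|\to\infty$, then along a subsequence
\[
u(x_j+x,y,t_j+t)\to u_\infty(x,t),\qquad p(x_j+x,t_j+t)\to p_\infty(x,t)
\]
locally uniformly, where $u_\infty$ and $p_\infty$ are isospectral KdV solutions.
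\item Replace $w$ by $\eps w$. There are $\eps_0>0$ and constants $C_k$ such that for $0\le\eps\le\eps_0$ and all $k$
\[
\|p_0-q\|_{C^k(\R)}\le C_k\eps^2,\qquad\sup_{t\in\R}\|u(\cdot,\cdot,t)-p(\cdot,t)\|_{C^k(\R\times\T)}\le C_k\eps .
\]
\item If $q$ is steplike finite-gap, then so is $p_0$, and its backgrounds have the same spectra as $q_\pm$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (iv) follow from Lemmas~\ref{lemT}, \ref{lemC}, and \ref{lemB}.

The first estimate in (iii) is in Theorem~\ref{thmR}. By Lemma~\ref{lemC} the bounds on $p$ are uniform in $\eps$. By {\bf III (d)}, $T$ and its derivatives have norm $O(\eps)$ for all $(x,y,t)$. The Neumann series for \eqref{sie} gives $s=O(\eps)$ in every $C^k$.

For (ii), choose a subsequence as in Lemma~\ref{lemL} along which the translates of $u$ and $p$ converge. Fix $(x,y,t)$. Every weak limit of $h(x_j+x,y,t_j+t)$ solves \eqref{rhl} with $c=1$ and background $p_\infty$. By Corollary~\ref{corV} this problem has only one solution, and it does not involve $y$. By Lemma~\ref{lemB}, the translates of $s$ converge with their spatial derivatives to a function $s_\infty(x,t)$. Hence the translates of $u_y$ and $v$ tend to zero, and $u_\infty=p_\infty+2s_\infty'$ solves \eqref{kdv}. As the sequence was arbitrary, $\sup|u_y|\to0$.

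It remains to prove isospectrality. The limiting row $(a,b)$ is independent of $y$ and makes \eqref{row} vanish. So $\psi\mapsto a\psi+b\psi'$ maps Schr\"odinger solutions for $p_\infty$ to those for $u_\infty$. The matrix $D$ of this map is real and holomorphic for $|\eta|<\frac12$ and bounded in $x$. Its determinant
\[
\det D=a(a+b')-b\big(a'+(p_\infty-z)b\big)=\mu_+\mu_-+g(\mu_+\mu_-'-\mu_+'\mu_-)
\]
has the multiplicative jump $d_+d_-$ and tends to $1$ along $\R$, by (C3). Let $Y$ be the exponential of the Cauchy integral of $\log(d_+d_-)$ over $\Gamma$. This density is real, with summable sup norms on the lines. So $Y^{\pm1}$ are bounded, and $Y>0$ on $\R$. Then $Y^{-1}\det D$ is entire, polynomially bounded, and tends to $1$ along $\R$. Thus $\det D=Y$, and Remark~\ref{remD} applies.
\end{proof}

\begin{remark}
By (ii), wherever $p$ approaches a constant, $u$ approaches the same constant. Wherever $p$ approaches a soliton or a finite-gap wave, $u$ approaches one with the same eigenvalue or band edges. Only the phases may differ, and they are determined by \eqref{rhl}. The case of constant $q_-<q_+$ is the dispersive shock wave.
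\end{remark}

\begin{remark}
Other transverse periods reduce to $2\pi$ by scaling. The class $\cT$ is unchanged by compactly supported smooth modifications (Appendix~\ref{appB}). So the $y$-mean of a perturbation can be absorbed into $q$.
\end{remark}

\appendix

\section{Estimates for the Jost solutions}\label{appA}

We complete the proof of Lemma~\ref{lemD} for the sign $+$. Fix a compact interval $I\supset[-L,L]$ and use the norms $\sum_l\br l^k\|f_l\|_{C^k(I)}$. Put $\ka_l=\sqrt{-\zeta_l}$, and let $K_l(x,x')$ be the kernel of $\E^{\ka x}\mathcal G_+\E^{-\ka x}$ on the $l$-th mode. On $I\times I$,
\begin{equation}\label{ker}
|(\pa_x+\pa_{x'})^kK_l|\le C_k\br{\ka_l}^{-1}\exp\big(-|\Re\ka_l-\Re\ka|\,|x-x'|\big).
\end{equation}
For Volterra modes this is the usual estimate by successive approximation. Here $x<x'$ and $\Re\ka_l\le\Re\ka$, and the derivative $\pa_x+\pa_{x'}$ falls only on $q$. For the other modes $|\Im\zeta_l|\ge\frac12$ and $\Re\ka_l\ge\Re\ka$. There we use Lemma~\ref{lemW} and $G(x,x')=g(x')\exp\int_{x'}^xm_\pm$ for $\pm(x-x')\ge0$.

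The integral of \eqref{ker} over $x'\in I$ is at most $C_k\br\ka^{-1}$. This is clear if $|\ka_l|\ge|\ka|/4$. Otherwise $|\la|\le|z|/16$, so that $\Re\ka-\Re\ka_l\ge|\ka|/4$. Thus $\E^{\ka x}\mathcal G_+w\,\E^{-\ka x}$ has norm at most $C_k\br\ka^{-1}$. It is compact, since each $K_l$ is smoothing and their norms tend to zero as $|l|\to\infty$. Together with the injectivity proved in Section~\ref{secD}, this bounds $\E^{\ka x}(1+\mathcal G_+w)^{-1}\E^{-\ka x}$ uniformly on all $S_n$. In particular, $N:=N_+=1+O(\ka^{-1})$ for $\eta\ge\frac18$.

{\bf III (a)}. The heat equation reads $2m_+N'=N_y-N''+wN$. Hence $N'=-w/(2\ka)+O(\ka^{-2})$. By \eqref{mean}, $N(L,y)-N(-L,y)=O(\ka^{-2})$. So it suffices to show that each mode of $N-1$ is $O(\ka^{-2}\br l^{-k})$ at one of the points $\pm L$. The Volterra modes vanish at $L$. The other modes satisfy
\[
N_l'=\big(m_\pm(\zeta_l)-m_+(z)\big)N_l=\big(\ka\mp\ka_l+O(1)\big)N_l\quad\text{at }x=\pm L .
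\]
For large $z$ one of these two factors has modulus at least $|\ka|/2$, and the claim follows.

{\bf III (b)}. For $x\ge L$ we have $N_n^\ri=r_+\ov{\psi_+}/\psi_+$. So $|r_+|\le C_k\br\ka^{-2}n^{-k}$ by {\bf (a)}. The logarithmic derivative of this mode is $-2\I\Im m_+$, which is comparable to $\sqrt\la$ for large $\la\ge n^2$. Since all $x$-derivatives of $N$ are bounded, $|r_+|\le C_k\la^{-k/2}$ there. Combining the two bounds gives the claim.

{\bf III (c)}. For $x\le-L$ we have $N_0=A_++B$, where $B$ is a multiple of $\psi_-/\psi_+$, so that $B'=B/g$. All derivatives of $N_0$ at $-L$ are bounded. Hence $B(-L)=O(\ka^{-k})$ for every $k$. Lemma~\ref{lemW} (ii) gives the decay in $x$, since $B$ is proportional to $\psi_-^2/g$.

{\bf III (d)}. All the above bounds on $N-1$ carry a factor $\eps$. Because $w$ has zero $y$-mean, $(wN)_0=(w(N-1))_0$. One more use of \eqref{jost} gives $N_0-1=O(\eps^2\ka^{-2})$ on $I$. This extends to all $x$ as in {\bf (c)}.

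{\bf II}. The uniform bound on the inverse shows that $\Phi\in E(z)$ and its derivatives are $O(\E^{C|\ka|})$ on $I$ in terms of a mean frame. The determinant of the transition from this frame to any other tends to $1$ on $|\eta|=\frac38$, by {\bf III}. By Phragm\'en--Lindel\"of it does so in the strip. It has no zeros, so it is positive on $\R$ and bounded away from zero. This bounds the inverse transitions as well.

\section{Proofs of Lemmas \ref{lemT} and \ref{lemC}}\label{appB}

Near the positive axis put $k=\sqrt z$. Let
\[
\omega_N(k,x)=\I k+\sum_{j=1}^Nc_j(x)(\I k)^{-j}
\]
be the truncated expansion of $m_+$ for $\eta>0$. The $c_j$ are real, and $\omega_N(-k,x)$ is the expansion of $m_-$. For real $k$ let $\omega$ be any function with this complete expansion. For large $\la$ put
\[
\rho_+=\left|\frac{m_+-\omega}{m_+-\ov\omega}\right|,\qquad\rho_-=\left|\frac{m_--\ov\omega}{m_--\omega}\right|\qquad\text{at }\la+\I0.
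\]
The numbers $\rho_+$, $\rho_-$, $R_q$ are the pseudo-hyperbolic distances between $m_+$, $\omega$, $\ov{m_-}$. So $|\rho_+-\rho_-|\le R_q\le\rho_++\rho_-$.

The function $\omega_N$ solves the Riccati equation up to $O(k^{-N})$. Hence a transfer matrix over a compact interval maps $\omega$ to $\omega+O(k^{-\infty})$. It follows that $\rho_\pm$ are independent of $x$ up to $O(k^{-\infty})$. In particular $\rho_\pm=O(k^{-\infty})$ if the potential vanishes near $\pm\infty$. Therefore
\begin{equation}\label{rho}
q\in\cT\iff\int^\infty\la^N(\rho_++\rho_-)\,d\la<\infty\quad\text{for all }N .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemT}]
If $R_{q_+}=0$ above some energy, then $m_+[q_+]$ continues to a function of $k$ which is holomorphic near infinity apart from a simple pole. So its expansion holds on the real axis, uniformly in $x$.

If $q_+$ is periodic, its monodromy matrix in the basis $(1,\omega)^T,(1,\ov\omega)^T$ is
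\[
\diag(\E^{\I\tau(k)},\E^{-\I\tau(k)})+O(k^{-\infty}),
\]
where $d\tau/dk$ tends to the period. So the expansion holds, with bounded Floquet solutions, wherever $|\sin\tau|\ge k^{-N}$. The excluded set has measure $O(K^{1-N})$ in $[K,2K]$.

In both cases, away from that set, $m_+[q_+]+\omega_N[q]-\omega_N[q_+]$ solves the Riccati equation for $q$ with an error $O(k^{-N})$ in $L^1(0,\infty)$. The Volterra equation for the Jost solution then gives $\rho_+=O(k^{-N})$. The same holds for $\rho_-$. Since $N$ is arbitrary, \eqref{rho} follows.

Now let $p_0\in\cT$, and let $E$ lie below its spectrum. Put $\xi=\pi^{-1}\arg g(\la+\I0,x,t)$. Since $|\Re g^{-1}|\le|m_+-\ov{m_-}|$ and $R$ is conserved, we have $|\cos\pi\xi|\le R_{p_0}$. Hence $|\xi-\frac12|\le\frac12R_{p_0}$ for all $x,t$. In the exponential Herglotz representation
\[
\log\big(2\sqrt{E-z}\,g(z,x,t)\big)=\int_E^\infty\frac{\xi(\la,x,t)-\frac12}{\la-z}\,d\la ,
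\]
all moments of the density are therefore bounded uniformly in $x,t$. The coefficient of $z^{-j-1}$ on the left is a nonzero multiple of $\pa_x^{2j}p$ plus a polynomial in derivatives of order at most $2j-2$ (cf.\ \cite{GHSZ}). Induction on $j$, with interpolation for the odd orders, bounds all derivatives of $p$. The bounds depend only on $E$ and the moments of $R_{p_0}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemC}]
Let $e_L$ be the mean frame and $D=(\ell_L,\ell_L')e_L^{-1}$. This matrix is real and holomorphic, with positive determinant on $\R$ by \eqref{det}. As a M\"obius map it takes $m_+[q]$ to $m_+[p_0]$ at $x=L$. On $\eta=\frac38$ it takes $m_-[q]+O(k^{-\infty})$ to $m_-[p_0]$, by {\bf III (c)}.

Let $P_q$ have columns $(1,\omega_N[q](\pm k,L))^T$. By \eqref{fas} and symmetry,
\[
P_{p_0}^{-1}DP_q=\diag\big(1+o(1),1+o(1)\big)+O(k^{-N}),\qquad\la\to+\infty,
\]
on both lines $|\eta|=\frac38$. By Phragm\'en--Lindel\"of in the half-strip this also holds on $\R$. Hence $\rho_+[p_0]=\rho_+[q]+O(k^{-\infty})$. The same argument at $-L$ treats $\rho_-$. All estimates are uniform in small $\eps$. Together with \eqref{rho} and the preceding proof, this gives the first claim.

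Now assume \eqref{step} with finite-gap $q_\pm$. Repeat the proof of Theorem~\ref{thmR} with background $q_+$, with its solution space in place of $E(z)$, and with $\Phi_+=\psi_+$, $\Phi_-=A_-\psi_-$. Then $J=\diag(1,A_-)$ for all $x$. We obtain a potential $p_+=q_++2s_+'$ and a matrix as in Remark~\ref{remD}. So $p_+$ is finite-gap and isospectral to $q_+$.

On $\Sigma$ we have, as $x\to+\infty$,
\[
g[q]-g[q_+]=O(x^{-N}\ka^{-3})\quad\text{for every }N .
\]
For $|\ka|\le\sqrt x$ this follows from the resolvent identity and Lemma~\ref{lemW} (ii). For $|\ka|\ge\sqrt x$ it follows from the complete expansions. By this estimate and {\bf III (c)}, the two versions of \eqref{sie0} differ by $O(x^{-N})$, with all derivatives. Their operators are uniformly invertible, and $J-I=O(\ka^{-2})$. So their solutions differ by $O(x^{-N})$ in the fast norm. Hence $p_0-p_+$ decays rapidly at $+\infty$ with all derivatives. The left end is treated in the same way.
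\end{proof}

\begin{thebibliography}{99}
\bibitem{ABF} M. J. Ablowitz, D. Bar Yaacov, and A. S. Fokas, \emph{On the inverse scattering transform for the Kadomtsev--Petviashvili equation}, Stud. Appl. Math. {\bf 69} (1983).
\bibitem{ABW} M. J. Ablowitz, G. Biondini, and Q. Wang, \emph{Whitham modulation theory for the Kadomtsev--Petviashvili equation}, Proc. R. Soc. A {\bf 473} (2017).
\bibitem{An} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. {\bf 390} (1988), 79--96.
\bibitem{BDHO} G. Biondini, S. Dyachenko, M. A. Hoefer, and N. J. Ossi, \emph{Modulation theory for lumps and interactions between lumps and a mean field in the Kadomtsev--Petviashvili equation}, arXiv:2606.14986.
\bibitem{BPPP} M. Boiti, F. Pempinelli, A. K. Pogrebkov, and B. Prinari, \emph{Towards an inverse scattering theory for non decaying potentials of the heat equation}, arXiv:nlin/0101030.
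\bibitem{BET} A. Boutet de Monvel, I. Egorova, and G. Teschl, \emph{Inverse scattering theory for one-dimensional Schr\"odinger operators with steplike finite-gap potentials}, J. Anal. Math. {\bf 106} (2008), 271--316.
\bibitem{CLM} S.-N. Chow, K. Lu, and J. Mallet-Paret, \emph{Floquet theory for parabolic differential equations}, J. Differential Equations {\bf 109} (1994), 147--200.
\bibitem{CG} K. Clancey and I. Gohberg, \emph{Factorization of Matrix Functions and Singular Integral Operators}, Birkh\"auser, 1981.
\bibitem{DZ} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems}, Ann. of Math. {\bf 137} (1993), 295--368.
\bibitem{EGKT} I. Egorova, Z. Gladka, V. Kotlyarov, and G. Teschl, \emph{Long-time asymptotics for the Korteweg--de Vries equation with steplike initial data}, arXiv:1210.7434.
\bibitem{EGT} I. Egorova, K. Grunert, and G. Teschl, \emph{On the Cauchy problem for the Korteweg--de Vries equation with steplike finite-gap initial data I}, Nonlinearity {\bf 22} (2009), 1431--1457.
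\bibitem{ET} I. Egorova and G. Teschl, \emph{On the Cauchy problem for the Korteweg--de Vries equation with steplike finite-gap initial data II}, arXiv:0909.1576.
\bibitem{GHSZ} F. Gesztesy, H. Holden, B. Simon, and Z. Zhao, \emph{Higher order trace relations for Schr\"odinger operators}, Rev. Math. Phys. {\bf 7} (1995).
\bibitem{Gr} P. G. Grinevich, \emph{Nonsingularity of the direct scattering transform for the KP II equation with a real exponentially decaying-at-infinity potential}, Lett. Math. Phys. {\bf 40} (1997).
\bibitem{HLP} M. Haragus, J. Li, and D. E. Pelinovsky, \emph{Counting unstable eigenvalues in Hamiltonian spectral problems via commuting operators}, arXiv:1609.05125.
\bibitem{KP} B. B. Kadomtsev and V. I. Petviashvili, \emph{On the stability of solitary waves in weakly dispersive media}, Sov. Phys. Dokl. {\bf 15} (1970), 539--541.
\bibitem{KPFS} P. Kalamvokas, V. G. Papageorgiou, A. S. Fokas, and L.-Y. Sung, \emph{A semi-periodic initial-value problem for the Kadomtsev--Petviashvili II equation}, arXiv:2303.10745.
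\bibitem{Ko} S. Kotani, \emph{Construction of KdV flow: a unified approach}, Peking Math. J. {\bf 6} (2023).
\bibitem{Kr} I. M. Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys {\bf 44} (1989).
\bibitem{KSF} E. A. Kuznetsov, M. D. Spector, and G. E. Fal'kovich, \emph{On the stability of nonlinear waves in integrable models}, Physica D {\bf 10} (1984).
\bibitem{MLT} A. Mikikits-Leitner and G. Teschl, \emph{Long-time asymptotics of perturbed finite-gap Korteweg--de Vries solutions}, arXiv:1008.3698.
\bibitem{Mz} S. Mizohata, \emph{Unicit\'e du prolongement des solutions pour quelques op\'erateurs diff\'erentiels paraboliques}, Mem. Coll. Sci. Univ. Kyoto Ser. A {\bf 31} (1958).
\bibitem{Mi} T. Mizumachi, \emph{Stability of line solitons for the KP-II equation in $\R^2$}, Mem. Amer. Math. Soc. {\bf 238} (2015).
\bibitem{MT} T. Mizumachi and N. Tzvetkov, \emph{Stability of the line soliton of the KP-II equation under periodic transverse perturbations}, Math. Ann. {\bf 352} (2012), 659--690.
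\bibitem{Po} L. Pompili, \emph{On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$}, arXiv:2412.12530.
\bibitem{SY} M. Sodin and P. Yuditskii, \emph{Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum}, Comment. Math. Helv. {\bf 70} (1995).
\bibitem{Wa} Y. Wang, \emph{Global well-posedness of the Korteweg--de Vries equation with smooth non-decaying initial data}, arXiv:2612.41665.
\bibitem{Wu} D. Wu, \emph{Stability of Kadomtsev--Petviashvili multi-line solitons}, Nonlinearity {\bf 38} (2025).
\bibitem{ZS} V. E. Zakharov and A. B. Shabat, \emph{A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem I}, Funct. Anal. Appl. {\bf 8} (1974).
\bibitem{Zh} X. Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. {\bf 20} (1989), 966--986.
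\end{thebibliography}

\end{document}
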